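\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{coro}{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\W}{\mathcal W}
\newcommand{\lag}{\langle}
\newcommand{\rag}{\rangle}
\newcommand{\la}{\lambda}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\qed}{\hfill $\Box$\medskip}

\title{On a complex form of the Brascamp-Lieb inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that multilinear forms with an arbitrary complex Gaussian kernel are
saturated by Gaussian functions when all exponents lie in $(1,2]$, and that the
bound $2$ cannot be raised. The squared norm turns out to be a Brascamp-Lieb
constant in phase space. This leads to the equality cases, and to the exact
rate of decay of multilinear oscillatory integrals with quadratic phase.
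\end{abstract}

\noindent{\bf Introduction}

Let $B_j$ be linear maps from $\R^n$ onto $\R^{n_j}$, and let $Q$ be a complex
symmetric matrix with non-negative real part. This paper is about the norm on
$L_{p_1}(\R^{n_1})\times\cdots\times L_{p_m}(\R^{n_m})$ of the form
\begin{equation}\label{form}
\Lambda(f_1,\ldots,f_m)=\int_{\R^n}e^{-\pi\lag Qx,x\rag}\prod_{j=1}^m f_j(B_jx)\,dx .
\end{equation}
One says that $\Lambda$ is saturated by Gaussian functions if they suffice to
compute this norm.

Two large families of forms are known to have this property. In the first one,
$Q$ is real. This is the inequality of Brascamp and Lieb \cite{BL}, in the
generality reached by Lieb \cite{L}. For $Q=0$, Barthe \cite{Ba} reproved it
together with its converse, and Bennett, Carbery, Christ and Tao \cite{BCCT}
determined when the norm is finite. In the second family, $Q$ is complex but
$m=2$. The model is Beckner's theorem on the Fourier transform \cite{Be}, which
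Epperson \cite{E} and Lieb \cite{L} extended to other kernels, in a range of
exponents containing $p_1,p_2\le2$.

The proofs for the first family need a positive kernel. Lieb's proof for the
second one uses the multiplicativity of operator norms under tensor products,
which has no general counterpart for three functions or more. For complex $Q$
and $m\ge3$ we know only of special results, such as Lieb's bound for the
ambiguity function \cite{L2}, or the hypercontractive inequalities of
Ivanisvili and Kalantzopoulos \cite{IK}, where each factor enters through its
modulus.

\vspace{4mm}
Section 1 establishes Gaussian saturation for every $m$ and every $Q$, when
$1<p_j\le2$. The idea is that $|\Lambda|^2$ is the integral of a product of
Wigner functions against a {\em positive} Gaussian measure. Beckner's
inequality and the real Brascamp-Lieb inequality then apply, and a symplectic
symmetry shows that nothing is lost. The same range of exponents appears, for
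$Q=0$, in the stability theorem of Bennett and Christ \cite{BC}.

\vspace{4mm}
Section 2 shows that maximizers are Gaussian, if the exponents are less than
$2$ or if the kernel is non-degenerate.

\vspace{4mm}
Section 3 is devoted to multilinear oscillatory integrals. Their decay was
studied by Phong, Stein and Sturm \cite{PSS}, by Christ, Li, Tao and Thiele
\cite{CLTT} and, through phase space decompositions, by Gressman and Urheim
\cite{GU}. In our range of exponents, we find the exact rate for every quadratic
phase. We also characterize the smooth phases with the fastest possible decay,
which gives a multilinear version of H\"ormander's theorem \cite{Ho}.

\vspace{4mm}
Section 4 explains the restriction on the exponents. Beyond $2$, functions built
from Weyl sums can do infinitely better than all Gaussians. Our examples use
many functions, and we do not determine the full range of saturation for each
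fixed $m$.

\section{Proof of Gaussian saturation}

We begin with the notation. The scalar product is extended bilinearly to complex
vectors, $\hat g(\xi)=\int g(v)e^{-2\pi i\lag v,\xi\rag}dv$, and $1/p+1/p'=1$.
A {\em Gaussian} is an integrable function of the form $e^q$, where $q$ is a
complex polynomial of degree two. The {\em centered} ones are the multiples of
$g_Z(u)=e^{-\pi\lag Zu,u\rag}$, with $Z$ complex symmetric and $\re Z$ positive
definite.

We write $Q=P+iS$ with $P,S$ real, and we assume that $\cap_j\ker B_j=\{0\}$.
Thus $B=(B_1,\ldots,B_m)$ is an injection of $\R^n$ into $\R^N$, where
$N=\sum n_j$, and (\ref{form}) converges for Schwartz functions. Let
$\|\Lambda\|\in(0,\infty]$ be the supremum of $|\Lambda(f)|/\prod\|f_j\|_{p_j}$
over such functions.

Fix a right inverse $C:\R^n\to\R^N$ of $B^*$. We normalize the Lebesgue measure
$d\eta$ on $\ker B^*$ so that $d\xi=d\omega\,d\eta$ when $\xi=C\omega+\eta$.
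For $z=(x,w,\eta)$ in $E=\R^n\times\R^n\times\ker B^*$, set
$$\xi(z)=C(Sx+P^{1/2}w)+\eta,\qquad \pi_jz=(B_jx,\xi_j(z))\in\R^{2n_j},$$
$$d\mu(z)=2^{n/2}e^{-2\pi(\lag Px,x\rag+|w|^2)}\,dx\,dw\,d\eta .$$
Finally, let
$$a_j=1-\frac1{p_j},\qquad b_j=\frac2{p_j}-1,\qquad
\kappa_p=\Big(\frac{p^{1/p}}{p'^{\,1/p'}}\Big)^{1/2}.$$

\begin{theo}\label{main}
Let $1<p_j\le2$ for $j=1,\ldots,m$. Let $D$ be the largest constant such that
$$\Big|\det\Big(Q+\sum_jB_j^*Z_jB_j\Big)\Big|\ge D\prod_j(\det\re Z_j)^{1/p_j}$$
for all complex symmetric $Z_j$ with positive definite real part. Let $M$ be the
smallest constant such that, for all $F_j\ge0$ on $\R^{2n_j}$ and $U_j\ge0$ on
$\R^{n_j}$,
\begin{equation}\label{phase}
\int_E\prod_jF_j(\pi_jz)^{a_j}U_j(B_jx)^{b_j}\,d\mu(z)\le
M\prod_j\Big(\int F_j\Big)^{a_j}\Big(\int U_j\Big)^{b_j}.
\end{equation}
Then, in $(0,\infty]$,
$$\|\Lambda\|^2=\frac1D\prod_jp_j^{n_j/p_j}=M\prod_j\kappa_{p_j}^{n_j}.$$
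\end{theo}

\noindent{\bf Remark 1:} The middle term is the supremum of
$|\Lambda(g)|^2/\prod\|g_j\|_{p_j}^2$ over centered Gaussians. So the first
equality expresses Gaussian saturation.

\medskip
\noindent{\bf Remark 2:} By Fubini's theorem, the constant $M$ is multiplicative
under products of data. Hence $\|\Lambda\otimes\Lambda'\|=\|\Lambda\|\,\|\Lambda'\|$
for two forms of type (\ref{form}). When $B$ is the identity and all $p_j=2$,
the theorem says that the largest overlap of a pure Gaussian state with product
states can be computed on Gaussian product states.

\medskip
Two known results will be used. The first is Theorem 6.2 of \cite{L}. (If one of
the maps is not onto, both constants in it are infinite.)

\begin{theo}[Lieb]\label{lieb}
Let $q$ be a non-negative quadratic form on a Euclidean space, let $T_i$ be
linear maps on this space, and let $0<c_i\le1$. The best constant $K$ in
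$\int e^{-q}\prod(h_i\circ T_i)^{c_i}\le K\prod(\int h_i)^{c_i}$, for $h_i\ge0$,
is the same as for real centered Gaussians $h_i$.
\end{theo}

\begin{theo}[Beckner \cite{Be}, Lieb \cite{L}]\label{beck}
For $1<p\le2$ and $g\in L_p(\R^k)$, one has $\|\hat g\|_{p'}\le\kappa_p^k\|g\|_p$.
Equality holds for $g(v)=ce^{-\lag Xv,v\rag+\lag\ell,v\rag}$, with $X$ real
positive definite, $\ell\in\C^k$ and $c\in\C$. If $p<2$, it holds only for these
functions.
\end{theo}

The Wigner function of $f$ is the real function
$$\W f(u,\xi)=\int f(u+v/2)\,\overline{f(u-v/2)}\,e^{-2\pi i\lag v,\xi\rag}\,dv .$$
We measure it in the mixed norm
$\|\Phi\|_{p,p'}=(\int\|\Phi(u,\cdot)\|_{p'}^p\,du)^{1/p}$, and we put
$$\Pi(\Phi_1,\ldots,\Phi_m)=\int_E\prod_j\Phi_j(\pi_jz)\,d\mu(z).$$
Five lemmas lead to Theorem~\ref{main}. The first three give the upper bound.

\begin{lem}\label{square}
Let $\Phi_j$ be Schwartz functions, let $\Phi$ be their tensor product, and let
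$\check\Phi(u,v)=\int\Phi(u,\xi)e^{2\pi i\lag v,\xi\rag}d\xi$. Then
\begin{equation}\label{check}
\Pi(\Phi_1,\ldots,\Phi_m)=\iint
e^{-2\pi\lag Px,x\rag-\frac\pi2\lag Py,y\rag-2\pi i\lag Sx,y\rag}\,
\check\Phi(Bx,By)\,dx\,dy .
\end{equation}
In particular, $|\Lambda(f_1,\ldots,f_m)|^2=\Pi(\W f_1,\ldots,\W f_m)$.
\end{lem}
{\bf Proof:} Since $\lag By,C\omega+\eta\rag=\lag y,\omega\rag$, Fourier
inversion on $\R^n$ gives
$$\int_{\ker B^*}\Phi(u,C\omega+\eta)\,d\eta
=\int_{\R^n}\check\Phi(u,By)e^{-2\pi i\lag\omega,y\rag}\,dy .$$
Take $u=Bx$ and $\omega=Sx+P^{1/2}w$. Integrating in $w$, then in $x$, we get
(\ref{check}). If $\Phi_j=\W f_j$ and $f=\otimes f_j$, then
$\check\Phi(u,v)=f(u+v/2)\overline{f(u-v/2)}$. In this case the right side of
(\ref{check}) is $\Lambda\overline\Lambda$, written in the variables $x\pm y/2$.
\qed

The next estimate is borrowed from the argument of \cite{L2}.

\begin{lem}\label{wig}
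For $1<p\le2$ and $f\in L_p(\R^k)$, one has
$\|\W f\|_{p,p'}\le\kappa_p^k\|f\|_p^2$, with equality for centered Gaussians.
\end{lem}
{\bf Proof:} Apply Theorem~\ref{beck} to
$f_u(v)=f(u+v/2)\overline{f(u-v/2)}$, and note that
$\int\|f_u\|_p^p\,du=\|f\|_p^{2p}$. If $f=g_{X+iY}$, then
\begin{equation}\label{fu}
f_u(v)=e^{-2\pi\lag Xu,u\rag-\frac\pi2\lag Xv,v\rag-2\pi i\lag Yu,v\rag},
\end{equation}
which is a case of equality for every $u$. \qed

For a positive definite matrix $A$ of size $2k$, let
$\Phi_A(\zeta)=e^{-2\pi\lag A\zeta,\zeta\rag}$. For an $m$-tuple
$\mathbf A=(A_j)$ of such matrices, of sizes $2n_j$, let
$$r(\mathbf A)=\frac{\Pi(\Phi_{A_1},\ldots,\Phi_{A_m})}
{\prod_j\|\Phi_{A_j}\|_{p_j,p_j'}}\,\cdot$$

\begin{lem}\label{mixed}
One has $\Pi(|\Phi_1|,\ldots,|\Phi_m|)\le M\prod\|\Phi_j\|_{p_j,p_j'}$. Moreover
$M=\sup r(\mathbf A)$.
\end{lem}
{\bf Proof:} We drop the index $j$. Given $\Phi\ge0$, let
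$s(u)=\|\Phi(u,\cdot)\|_{p'}$ and
\begin{equation}\label{fact}
F=\Phi^{p'}s^{p-p'},\qquad U=s^p,
\end{equation}
with $F=0$ where $s=0$. Then $\Phi=F^aU^b$ and $\int F=\int U=\|\Phi\|_{p,p'}^p$.
As $a+b=1/p$, the inequality follows from (\ref{phase}), and so does $r\le M$.

In the other direction, for all $F,U\ge0$, H\"older's inequality gives
$$\|F^aU^b\|_{p,p'}^p=\int\Big(\int F\,d\xi\Big)^{p-1}U^{2-p}\,du
\le\Big(\int F\Big)^{ap}\Big(\int U\Big)^{bp}.$$
By Theorem~\ref{lieb}, $M$ is approached by real centered Gaussians $F_j,U_j$.
For these, $F_j^{a_j}U_j^{b_j}$ is a multiple of some $\Phi_{A_j}$. Hence
$M\le\sup r$. \qed

The difficulty is now that most $\Phi_A$ are not Wigner functions. Completing
the square, we can write any positive definite $A$ in a unique way as
$$\lag A(u,\xi),(u,\xi)\rag=\lag Xu,u\rag+\lag G(\xi+Yu),\xi+Yu\rag ,$$
with $X,G$ positive definite and $Y$ a real square matrix. Then
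$\det A=\det X\det G$, and
\begin{equation}\label{norm}
\|\Phi_A\|_{p,p'}^{-2}=c\,(\det X)^{1/p}(\det G)^{1/p'}
=c\,(\det A)^{1/p}(\det G)^{-b},
\end{equation}
where $b=2/p-1$ and $c$ does not depend on $A$.

Let $J(u,\xi)=(\xi,-u)$ and $A^\#=J^*A^{-1}J$. A direct computation shows that
this involution acts on the parameters by
$$(X,G,Y)\longmapsto(G^{-1},X^{-1},Y^*).$$
So $A=A^\#$ if and only if $G=X^{-1}$ and $Y$ is symmetric. By (\ref{fu}),
$\Phi_A$ is then a positive multiple of $\W g_{X+iY}$.

\begin{lem}\label{dual}
One has $r(A_1^\#,\ldots,A_m^\#)=r(A_1,\ldots,A_m)$.
\end{lem}
{\bf Proof:} Let $X,G,Y$ be the block diagonal matrices made of the parameters
of the $A_j$. Formula (\ref{check}), with $y$ replaced by $2y$, shows that
$\Pi(\Phi_{A_1},\ldots,\Phi_{A_m})$ is a fixed multiple of
$$(\det G)^{-1/2}\iint e^{-2\pi[\lag(P+B^*XB)x,x\rag+\lag(P+B^*G^{-1}B)y,y\rag
+2i\lag(S+B^*YB)x,y\rag]}\,dx\,dy .$$
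Passing to the $A_j^\#$ exchanges the roles of $x$ and $y$ in the integral, and
turns the first factor into $(\det X)^{1/2}$. Thus $\Pi$ is multiplied by
$\prod(\det A_j)^{1/2}$. By (\ref{norm}), the denominator of $r$ is multiplied
by the same number. \qed

To reach a fixed point of the involution, we use the convexity given by the
Cauchy-Binet formula, as in section II of \cite{Ba}.

\begin{lem}\label{mid}
For every $\mathbf A$, there are $H_j=H_j^\#$ with $r(\mathbf H)\ge r(\mathbf A)$.
\end{lem}
{\bf Proof:} By simultaneous diagonalization,
$A_j=\sum_l v_{jl}\otimes v_{jl}$ and
$A_j^\#=\sum_l e^{t_{jl}}v_{jl}\otimes v_{jl}$ for some basis $(v_{jl})_l$. Set
$A_j(s)=\sum_l e^{st_{jl}}v_{jl}\otimes v_{jl}$, with parameter $G_j(s)$. Let $q$
be the matrix of the form $\lag Px,x\rag+|w|^2$ on $E$. By (\ref{norm}),
$$r(\mathbf A(s))^{-2}=c\,\det\Big(q+\sum_j\pi_j^*A_j(s)\pi_j\Big)
\prod_j(\det G_j(s))^{b_j}(\det A_j(s))^{-1/p_j}.$$
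The matrix $G_j(s)$ is a diagonal block of $A_j(s)$. So, by the Cauchy-Binet
formula, the first determinant and the $\det G_j(s)$ are positive combinations of
exponentials of $s$, hence log-convex. Also $\log\det A_j(s)$ is affine. Since
$b_j\ge0$, the function $\log r(\mathbf A(s))$ is concave. It takes the same value
at $0$ and $1$ by Lemma~\ref{dual}. Therefore $H_j=A_j(1/2)$ satisfies
$r(\mathbf H)\ge r(\mathbf A)$.

Now $H=H_j$ is the only positive definite solution of $HA^{-1}H=A^\#$, where
$A=A_j$. Applying $\#$ to this equation gives $H^\#(A^\#)^{-1}H^\#=A$, that is
$H^\#A^{-1}H^\#=A^\#$. Hence $H^\#=H$. \qed

\noindent{\bf Proof of Theorem~\ref{main}:} Lemmas~\ref{square}, \ref{mixed} and
\ref{wig} give
\begin{equation}\label{chain}
|\Lambda(f)|^2=\Pi\big((\W f_j)\big)\le\Pi\big((|\W f_j|)\big)
\le M\prod_j\|\W f_j\|_{p_j,p_j'}\le M\prod_j\kappa_{p_j}^{n_j}\|f_j\|_{p_j}^2 .
\end{equation}
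By Lemmas~\ref{mixed} and \ref{mid}, $M$ is the supremum of $r(\mathbf H)$ over
the tuples with $H_j=H_j^\#$. For such a tuple, each $\Phi_{H_j}$ is the Wigner
function of a centered Gaussian $g_j$. By Lemmas~\ref{square} and \ref{wig},
$$|\Lambda(g)|^2=r(\mathbf H)\prod_j\kappa_{p_j}^{n_j}\|g_j\|_{p_j}^2 .$$
So centered Gaussians approach the bound (\ref{chain}), and Remark 1 concludes.
\qed

\noindent{\bf Remark 3:} For arbitrary exponents, centered Gaussians do at least
as well as the other ones. Indeed, a Gaussian is obtained from a centered one by
translation and modulation. These operations preserve the norms and translate the
Wigner function. Completing the square shows that translating the $\Phi_{A_j}$
cannot increase $\Pi$.

\section{Equality cases}

In this section $1<p_j\le2$ and $\|\Lambda\|<\infty$, so that $\Lambda$ extends by
continuity to $\prod L_{p_j}$. A maximizer is a tuple of non-zero functions at
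which the norm is attained. We call the kernel non-degenerate if $n=N$ and $P$ is
positive definite.

\begin{theo}
Let $(f_1,\ldots,f_m)$ be a maximizer. Then $f_j$ is a Gaussian whenever $p_j<2$.
If the kernel is non-degenerate, all the $f_j$ are Gaussians.
\end{theo}
{\bf Proof:} The polarized form of Lemma~\ref{wig} shows that $\W$ is continuous
from $L_p$ to the mixed norm space. So (\ref{chain}) holds on $\prod L_{p_j}$, and
for a maximizer all its terms are equal. In the same way, Moyal's identity
\begin{equation}\label{moyal}
\Big|\int f\bar g\Big|^2=\iint\W f\;\W g
\end{equation}
extends to $f\in L_p$ when $g$ is a Gaussian. We first show that the function
$f=f_j$ in question satisfies $\W f\ge0$.

Suppose that $p_j<2$. For almost every $u$, the function $f_u$ is a case of
equality in Theorem~\ref{beck}. Thus
$f_u(v)=c(u)e^{-\lag X_uv,v\rag+\lag\ell_u,v\rag}$ for almost every $v$. At almost
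every $u$ the function $f$ is approximately continuous, and letting $v$ tend to
$0$ gives $c(u)=|f(u)|^2$. Since $f_u(-v)=\overline{f_u(v)}$, the vector $\ell_u$
is imaginary when $c(u)\ne0$. Hence the Fourier transform of $f_u$ is
non-negative.

Suppose now that the kernel is non-degenerate. Then $(\pi_1,\ldots,\pi_m)$ is a
bijection of $E$ onto $\R^{2N}$. Equality in the first inequality of (\ref{chain})
says that $\prod_j\W f_j(\zeta_j)\ge0$ for almost every $(\zeta_j)$. So each
$\W f_j$ has a constant sign, which is positive by (\ref{moyal}).

We finish with Hudson's argument \cite{Hu}. The entire function
$$h(\zeta)=\int f(u)e^{-\pi|u|^2+2\pi\lag\zeta,u\rag}\,du$$
satisfies $|h(\zeta)|\le Ke^{K|\zeta|^2}$. It does not vanish, by (\ref{moyal}),
because Gaussians have strictly positive Wigner functions. Therefore $\log h$ is a
polynomial of degree at most two. The function $\xi\mapsto h(-i\xi)$ is the Fourier
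transform of $fe^{-\pi|u|^2}$. It lies in $L_{p_j'}$, so it is a Gaussian. Thus $f$
is the exponential of a quadratic polynomial, and it belongs to $L_{p_j}$. \qed

By Remark 3, if all $p_j<2$, then a maximizer exists exactly when the constant $D$
is achieved.

\section{Applications to oscillatory integrals}

We keep the assumption $1<p_j\le2$. In this section, implicit constants are
independent of $\la$ and of the functions.

\subsection{Boundedness}

For a real symmetric matrix $S$, consider the $N$-dimensional space
$$L_S=\{(x,\xi)\in\R^n\times\R^N\,;\;B^*\xi=Sx\},$$
with the maps $\pi_j(x,\xi)=(B_jx,\xi_j)$ and $\rho_j(x,\xi)=B_jx$. We define
$$h(S)=\max_V\Big(\dim V-\sum_j\big(a_j\dim\pi_jV+b_j\dim\rho_jV\big)\Big)\ge0,$$
where $V$ runs over the subspaces of $L_S$.

\begin{coro}\label{fin}
For $Q=iS$, the form $\Lambda$ is bounded if and only if $h(S)=0$.
\end{coro}
{\bf Proof:} As $P=0$, the variable $w$ can be integrated out, and (\ref{phase})
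is a Brascamp-Lieb inequality on $L_S$. It is homogeneous, because $2a_j+b_j=1$.
According to \cite{BCCT}, a homogeneous inequality with maps $T_i$ and exponents
$c_i$ has a finite constant if and only if $\dim V\le\sum c_i\dim T_iV$ for every
subspace $V$. \qed

\subsection{Rates of decay}

Let $\varphi$ be a smooth real function, and let $\psi\not\equiv0$ be smooth with
compact support. For $\la\ge1$, put
$$I_\la(f)=\int_{\R^n}e^{-2\pi i\la\varphi(x)}\psi(x)\prod_jf_j(B_jx)\,dx,
\qquad\sigma=\frac12\Big(n-\sum_j\frac{n_j}{p_j}\Big).$$
Writing $V_j$ for the projection on $\R^{n_j}$ of a subspace $V$ of $\R^N$, we
introduce the condition
\begin{equation}\label{loc}
\dim V\le\sum_ja_j\dim V_j\quad\mbox{for every subspace $V$ of $\ker B^*$.}
\end{equation}
It is void when $n=N$, and it holds as soon as $h(S)=0$ for some $S$.

\begin{theo}\label{decay}
{\rm(a)} Let $\varphi(x)=\frac12\lag Sx,x\rag$. If {\rm(\ref{loc})} holds, then
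$$\|I_\la\|\asymp\la^{-\sigma+h(S)/2}.$$
Otherwise $I_\la$ is unbounded.

{\rm(b)} For every $\varphi$, one has
$\liminf_{\la\to\infty}\la^\sigma\|I_\la\|>0$. If $h(\nabla^2\varphi(x))=0$ on the
support of $\psi$, then $\|I_\la\|=O(\la^{-\sigma})$ as $\la\to\infty$. Conversely,
this estimate implies that $h(\nabla^2\varphi(x))=0$ wherever $\psi(x)\ne0$.
\end{theo}

We need two variants of the real inequality, with exponents $c_i\in[0,1]$ and
functions $h_i\ge0$. In the first one, a map which is not onto is handled by
restricting $h_i$ to its range.

\begin{theo}[Maldague \cite{M}]\label{mal}
Let $T_i$ be linear maps, and let
$\gamma=\max_V(\dim V-\sum c_i\dim T_iV)$. If the $h_i$ are constant on the cubes
of the unit grid and $R\ge1$, then
$\int_{|z|\le R}\prod h_i(T_iz)^{c_i}dz\lesssim R^\gamma\prod(\int h_i)^{c_i}$.
\end{theo}

\begin{theo}[Bennett, Bez, Buschenhenke, Cowling, Flock \cite{BBBCF}]\label{nl}
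Let $T_i$ be smooth submersions near $z_0$. Assume that the linear maps $dT_i(z_0)$
and the exponents $c_i$ have a finite Brascamp-Lieb constant. Then
$\int_O\prod h_i(T_iz)^{c_i}dz\lesssim\prod(\int h_i)^{c_i}$ for some neighbourhood
$O$ of $z_0$.
\end{theo}

\noindent{\bf Proof of Theorem~\ref{decay}:} Set $R=\la^{1/2}$.

\medskip
{\em Lower bounds in {\rm(b)}.} Fix $x_0$ with $\psi(x_0)\ne0$, and let
$\theta=C\nabla\varphi(x_0)$. For smooth $g_j$ with compact support, take
$f_j(u)=g_j(R(u-B_jx_0))e^{2\pi i\la\lag\theta_j,u\rag}$. By Taylor's formula,
$R^n|I_\la(f)|$ tends to $|\psi(x_0)\Lambda(g)|$, where $\Lambda$ is the form with
$Q=i\nabla^2\varphi(x_0)$. Hence
$$\liminf_{\la\to\infty}\la^\sigma\|I_\la\|\ge|\psi(x_0)|\,\|\Lambda\| .$$
With Corollary~\ref{fin}, this gives the first and the last assertions of (b).

\medskip
{\em Lower bound in {\rm(a)}.} Translating or modulating $\psi$ does not change
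$\|I_\la\|$, because linear phases can be absorbed in the $f_j$. By the inversion
formula for the windowed Fourier transform, $e^{-\pi|x|^2}$ is an absolutely
convergent superposition of such copies of $\psi$. So it is enough to treat the
cut-off $e^{-\pi|x|^2}$. After a dilation, the norm is then
$\la^{-\sigma}\|\Lambda\|$, with $Q=R^{-2}I_n+iS$. By Theorem~\ref{main}, we have
to show that $M\gtrsim R^{2h(S)}$.

Let $V$ be a subspace of $L_S$, and let $V_R$ be its ball of radius $R$. Let $F_j$
and $U_j$ be the characteristic functions of the $K/R$-neighbourhoods of
$\pi_jV_R$ and $\rho_jV_R$, where $K$ is a large constant. The integrand in
(\ref{phase}) equals $1$ when $|w|\le1$ and $(x,CSx+\eta)$ is within $1/R$ of $V_R$.
So the left side is $\gtrsim R^{2\dim V-N}$, whereas
$$\int F_j\lesssim R^{2\dim\pi_jV-2n_j},\qquad
\int U_j\lesssim R^{2\dim\rho_jV-n_j}.$$
The best choice of $V$ gives the claim. If a subspace $V$ of $\ker B^*$ violates
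(\ref{loc}), we keep $R$ fixed and use arbitrarily large balls of $\{0\}\times V$
instead of $V_R$. This gives $M=\infty$.

\medskip
{\em Upper bounds.} Choose real smooth functions $\chi_j$ with compact support, such
that $\chi=\otimes\chi_j$ satisfies $\int\chi(By)^2dy=1$. Let
$$\Gamma_j(u,\xi)=\int f_j\big((u+v)/R\big)\chi_j(v)e^{-2\pi i\lag v,\xi\rag}dv .$$
As in Lemma~\ref{wig},
$\|\Gamma_j\|_{p_j,p_j'}\lesssim R^{n_j/p_j}\|f_j\|_{p_j}$. By the reproducing
inequality \cite[Lemma 11.3.3]{G},
$$|\Gamma_j|\lesssim\Phi_j:=|\Gamma_j|*(1+|\cdot|)^{-2n_j-1}.$$
The function $\Phi_j$ obeys the same norm estimate as $\Gamma_j$. It is also
{\em regular at scale $1$}: its values at two points at distance at most $1$ are
comparable.

Write $x=(z+y)/R$ in $I_\la$, insert $\chi(By)^2$, and use Fourier inversion. This
gives
$$I_\la(f)=R^{-n}\iint k(z,\xi)\prod_j\Gamma_j(B_jz,\xi_j)\,d\xi\,dz,$$
$$k(z,\xi)=\int\chi(By)\,\psi\Big(\frac{z+y}R\Big)
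e^{2\pi i(\lag B^*\xi,y\rag-R^2\varphi((z+y)/R))}\,dy .$$
The kernel $k$ vanishes unless $z/R$ lies in a compact set $\Omega$, namely an
$O(1/R)$-neighbourhood of the support of $\psi$. The $y$-derivatives of order at
least two of the phase are bounded independently of $R$. Integration by parts
therefore yields
$$|k(z,\xi)|\lesssim(1+|B^*\xi-R\nabla\varphi(z/R)|)^{-n-1}.$$
Substitute $z=Rx$ and $\xi=R(C\nabla\varphi(x)+\eta)+C\omega$. The last bound
becomes $(1+|\omega|)^{-n-1}$, which is integrable. For fixed $\omega$, we factor
$\Phi_j(Ru,R\xi+(C\omega)_j)$ as in (\ref{fact}). The Jacobian $R^N$ is compensated
by the scaling of the mixed norms. So it remains to prove that
\begin{equation}\label{goal}
\int_\Omega\int_{\ker B^*}\prod_jF_j\big(B_jx,(C\nabla\varphi(x)+\eta)_j\big)^{a_j}
U_j(B_jx)^{b_j}\,d\eta\,dx
\lesssim K_R\prod_j\Big(\int F_j\Big)^{a_j}\Big(\int U_j\Big)^{b_j}
\end{equation}
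for $F_j,U_j$ regular at scale $1/R$. Here $K_R=R^{h(S)}$ in case (a), and $K_R=1$
in case (b), where we may take $\la$ large.

First restrict the integral to $|\eta|\le\delta$, for a small fixed $\delta$. In
case (a), the restricted inequality is Theorem~\ref{mal} on $L_S$, after a dilation
by $R$. In case (b), the differentials at $(x_0,0)$ of the maps in (\ref{goal}) are
the maps $\pi_j,\rho_j$ of $L_{\nabla^2\varphi(x_0)}$. So the restricted inequality
follows from Theorem~\ref{nl} and a finite covering of the support of $\psi$. In both
cases, only the values of $F_j$ on a fixed bounded set matter.

Now translate $\eta$ by $\nu\in\ker B^*$. The part $|\eta-\nu|\le\delta$ of the
integral is
$$\lesssim K_R\prod_jG_j(\nu_j)^{a_j}\Big(\int U_j\Big)^{b_j},\qquad
G_j(t)=\iint_{|\xi-t|\le K}F_j(u,\xi)\,du\,d\xi,$$
for a constant $K$. Each $G_j$ is bounded by a function which is constant on unit
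cubes and has integral $\lesssim\int F_j$. By (\ref{loc}), Theorem~\ref{mal} applies
on $\ker B^*$ with $\gamma=0$, hence on the whole of this space. Integrating in $\nu$
gives (\ref{goal}). \qed

\section{Link with Weyl sums}

The assumption $p_j\le2$ was used in Beckner's inequality and in the sign of $b_j$.
We now show that it cannot be removed.

\begin{theo}
Let $p>2$, and let $m\ge8p^2$ be even. There is a real symmetric $m\times m$ matrix
$T$ such that the form
$$\Lambda(f)=\int_{\R^m}e^{-i\pi\lag Tx,x\rag}\prod_jf_j(x_j)\,dx$$
has the following property. For all exponents $p_j\in[2,p]$, the ratio
$|\Lambda(f)|/\prod\|f_j\|_{p_j}$ is bounded on Gaussians, but $\|\Lambda\|=\infty$
as soon as one $p_j$ exceeds $2$.
\end{theo}
{\bf Proof:} Let $k=\lfloor\sqrt{2m}\rfloor$. We ask two things of $T$.
\begin{enumerate}
\item[(i)] For every set $I$ of $m/2$ indices, the block $T_{I,I^c}$ is invertible.
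\item[(ii)] For every $I$ and every real diagonal matrix $\Delta$, the kernel of
$T_{I,I}+\Delta$ has dimension at most $k$.
\end{enumerate}
Symmetric matrices of corank greater than $k$ have codimension
$(k+1)(k+2)/2>m$, while $\Delta$ has at most $m$ entries. So (i) and (ii) fail only
on a semi-algebraic set of positive codimension, and they hold on an open dense set.
We choose $T$ in this set with $T^{-1}=S_0+\sqrt2\,I_m$, where $S_0$ has rational
entries.

\medskip
{\em Gaussian functions.} By Remark 3, we may take the $f_j$ centered, with
$\|f_j\|_2=1$. Then $\W f_j=2\Phi_{A_j}$, where
$$A_j=e^{d_j}u_j\otimes u_j+e^{-d_j}v_j\otimes v_j,\qquad d_j\ge0,$$
and $(u_j,v_j)$ is an orthonormal basis of $\R^2$. The parameter $X_j=1/G_j$ of $A_j$
is at least $e^{-d_j}$. Thus
$$\|f_j\|_{p_j}^4=c\,X_j^{1-2/p_j}\gtrsim e^{-(1-2/p)d_j}.$$
We view $u_j$ and $v_j$ as linear forms on $\R^m$, through
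$x\mapsto(x_j,(Tx)_j)$. By Lemma~\ref{square},
$$|\Lambda(f)|^{-4}=c\,\det\Big(\sum_je^{d_j}u_j\otimes u_j+e^{-d_j}v_j\otimes v_j\Big).$$
So it suffices to bound this determinant from below by a constant multiple of
$\exp((1-2/p)\sum d_j)$.

We may assume that $d_1\ge\cdots\ge d_m$. By (i), the forms $u_1,\ldots,u_{m/2}$ are
independent, and the forms $u_j,v_j$ with $j>m/2$ span the dual of $\R^m$. By (ii),
the family $(u_j)_{j\le m}$ has rank at least $m-k$. Hence we obtain a basis from
this family by replacing at most $k$ of the $u_j$ by some $v_l$, with all the indices
involved larger than $m/2$.

Among the finitely many families of this shape, take the largest squared determinant.
It is a positive continuous function of the bases $(u_j,v_j)$, so it is bounded below
by compactness. The weight of the corresponding term in the Cauchy-Binet formula is
at least
$$\exp\Big(\sum d_j-2k\,d_{m/2+1}\Big)\ge\exp\Big(\big(1-\tfrac{4k}m\big)\sum d_j\Big).$$
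This is enough, since $4k/m\le2/p$.

\medskip
{\em General functions.} By Fourier transform, for some $c\ne0$,
$$\Lambda(f)=c\int e^{i\pi\lag T^{-1}\xi,\xi\rag}\prod_j\hat f_j(\xi_j)\,d\xi .$$
Let $q$ be a positive integer such that $qS_0$ has even integer entries. Let
$\theta\ge0$ be a non-zero smooth function supported in
$[-\varepsilon,\varepsilon]$. For a large integer $K$, we take all the $f_j$ equal to
the function $f$ defined by
$$\hat f(t)=e^{-i\pi\sqrt2\,t^2}\sum_{l=1}^K\theta\big(K(t-ql)\big).$$
The remaining phase is $\pi\lag S_0\xi,\xi\rag$. On the support of the integrand it
lies within $O(\varepsilon)$ of $2\pi\mathbb Z$. So $|\Lambda(f,\ldots,f)|\gtrsim1$,
if $\varepsilon$ is fixed small enough. Moreover $\|f\|_2=\|\theta\|_2$.

On the other hand, with $\alpha=\sqrt2\,q^2$,
$$f(x)=\int\theta(Ku)\,e^{-i\pi\sqrt2u^2+2\pi iux}
\sum_{l=1}^Ke^{-i\pi\alpha l^2+2\pi iql(x-\sqrt2u)}\,du .$$
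By Weyl's differencing, the squared modulus of the sum is at most
$$\sum_{|l|<K}\min\big(K,\mathrm{dist}(\alpha l,\mathbb Z)^{-1}\big)\lesssim K\log K,$$
because $\alpha$ is a quadratic irrational. Hence
$\|f\|_\infty\lesssim(\log K/K)^{1/2}$. It follows that $\|f\|_{p_j}$ tends to $0$
for every $p_j>2$ as $K\to\infty$, and therefore $\|\Lambda\|=\infty$. \qed

\begin{thebibliography}{99}
\bibitem{Ba} F. Barthe, On a reverse form of the Brascamp-Lieb inequality,
{\em Invent. Math.} 134 (1998), 335--361.
\bibitem{Be} W. Beckner, Inequalities in Fourier analysis, {\em Ann. of Math.} 102
(1975), 159--182.
\bibitem{BBBCF} J. Bennett, N. Bez, S. Buschenhenke, M. Cowling, T. Flock, On the
nonlinear Brascamp-Lieb inequality, {\em Duke Math. J.} 169 (2020), 3291--3338.
\bibitem{BCCT} J. Bennett, A. Carbery, M. Christ, T. Tao, The Brascamp-Lieb
inequalities: finiteness, structure and extremals, {\em Geom. Funct. Anal.} 17
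(2008), 1343--1415.
\bibitem{BC} J. Bennett, M. Christ, Remarks on Gaussian-stability for Brascamp-Lieb
inequalities, arXiv:2601.05551.
\bibitem{BL} H. J. Brascamp, E. H. Lieb, Best constants in Young's inequality, its
converse, and its generalization to more than three functions, {\em Adv. Math.} 20
(1976), 151--173.
\bibitem{CLTT} M. Christ, X. Li, T. Tao, C. Thiele, On multilinear oscillatory
integrals, nonsingular and singular, {\em Duke Math. J.} 130 (2005), 321--351.
\bibitem{E} J. Epperson, The hypercontractive approach to exactly bounding an
operator with complex Gaussian kernel, {\em J. Funct. Anal.} 87 (1989), 1--30.
\bibitem{GU} P. Gressman, E. Urheim, Multilinear oscillatory integral operators and
geometric stability, {\em J. Geom. Anal.} 31 (2021).
\bibitem{G} K. Gr\"ochenig, {\em Foundations of time-frequency analysis},
Birkh\"auser, 2001.
\bibitem{Ho} L. H\"ormander, Oscillatory integrals and multipliers on $FL^p$,
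{\em Ark. Mat.} 11 (1973), 1--11.
\bibitem{Hu} R. L. Hudson, When is the Wigner quasi-probability density
non-negative?, {\em Rep. Math. Phys.} 6 (1974), 249--252.
\bibitem{IK} P. Ivanisvili, P. Kalantzopoulos, preprint on complex
hypercontractivity for several functions, 2024.
\bibitem{L} E. H. Lieb, Gaussian kernels have only Gaussian maximizers,
{\em Invent. Math.} 102 (1990), 179--208.
\bibitem{L2} E. H. Lieb, Integral bounds for radar ambiguity functions and Wigner
distributions, {\em J. Math. Phys.} 31 (1990), 594--599.
\bibitem{M} D. Maldague, Regularized Brascamp-Lieb inequalities and an application,
{\em Q. J. Math.} 73 (2022), 311--331.
\bibitem{PSS} D. H. Phong, E. M. Stein, J. Sturm, Multilinear level set operators,
oscillatory integral operators, and Newton polyhedra, {\em Math. Ann.} 319 (2001),
573--596.
\end{thebibliography}

\end{document}
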